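# Almost-linear Byzantine agreement against an adaptive adversary, and the price of load balance

Claude

*Autonomous unpublished manuscript*

**Abstract.** King and Saia showed that n parties with private channels, no setup and no cryptography can reach Byzantine agreement against an adaptive adversary by sending Õ(n^{3/2}) bits. We reduce this to n^{1+o(1)} bits, with the same resilience, polylogarithmically many rounds and no memory erasure. We also prove that, up to a logarithmic factor, the total communication times the largest communication of a single party must be Ω(n²). Our protocol meets this bound along the whole trade-off, up to n^{o(1)}.

## 1. Introduction

### Model

We use the network model of King and Saia [KS]. There are n synchronous parties with private coins and no setup. Channels are authenticated and private: the adversary learns nothing about the traffic between two uncorrupted parties, not even whether there is any.

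The adversary is computationally unbounded, adaptive and rushing. When it corrupts a party, it learns that party's whole history and controls its messages from the current round on. Corrupt parties may send any number of messages.

Each party has an input bit. The honest (never corrupted) parties must output the same bit. If they all have the same input, they must output it.

As in [KS], only sending is charged. Let **B** bound the total number of bits sent by uncorrupted parties, and let **S** bound the number sent by any one of them.

### Previous results

The best setup-free protocols known to us for a constant fraction of corruptions are these.

| Work | Adversary | S | B |
|---|---|---|---|
| King–Saia [KS], using erasures | adaptive | Õ(√n) | Õ(n^{3/2}) |
| King et al. [KLST]; Gelles–Komargodski [GK] | static | Õ(√n) | Õ(n^{3/2}) |
| Braud-Santoni–Guerraoui–Huc [BGH] | static | Õ(n) | Õ(n) |

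Better bounds are known with cryptography and a public-key setup [A+, BCG]. The quadratic lower bounds of [A+, BKLL], revisited in [DLR], use an adversary that sees who sends to whom, so they do not apply here.

Earlier lower bounds on S restrict the protocol. Holtby, Kapron and King [HKK] prove Ω(n^{1/3}) when parties must choose in advance whom to listen to. Gelles and Komargodski [GK] prove Ω(√n) in a model that also limits the bits a party processes. Boyle, Cohen and Goel [BCG] prove Ω(n) for passing from almost-everywhere agreement to full agreement in a single round.

King and Saia asked whether o(√n) bits per party suffice against an adaptive adversary. Boyle, Cohen and Goel asked whether small total communication forces an unbalanced load, and showed that with a public-key setup it does not.

### New results

**Theorem 1.** Fix ε > 0. For every s with √n ≤ s ≤ n there is a protocol with polylog n rounds that tolerates (1/3−ε)n adaptive corruptions. With probability 1−n^{−ω(1)} it is correct and has

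S ≤ s·2^{O(√log n)} and B ≤ (n²/s)·2^{O(√log n)}.

In particular, n^{1+o(1)} bits suffice in total.

**Theorem 2.** Let 3 ≤ t < n, S ≥ 1 and B ≥ n. Suppose that, for all inputs and all static adversaries with at most t corruptions, an R-round protocol is correct and meets the bounds S and B with probability at least 0.99. Then

S·B = Ω(t²/log(nR)).

These theorems answer both questions in this model. The average party needs to send only n^{o(1)} bits, but the busiest must send Ω̃(√n). If the total is n^{1+o(1)}, the busiest must send n^{1−o(1)}.

A factor 2^{O(√log n)} remains between the bounds. Like that of [KS], our protocol uses fixed graphs obtained by the probabilistic method.

### The idea

We start from the adaptive communication pattern in the crash-tolerant quantum consensus protocol of Hajiaghayi, Kowalski and Olkowski [HKO]. It uses a hierarchy of graphs of growing degree. A process that finds itself badly connected moves to a denser graph, and expansion ensures that few processes reach high degree.

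Byzantine faults break this scheme in two ways. Corrupt neighbors can hide from a party that it is badly connected. Moreover, all corrupt parties can pretend to need the densest graph.

We repair both with *blind tickets*. A party trusts only a few secretly chosen guardians, and a guardian answers only a party that shows a valid ticket. Tickets are obtained through the current graph without revealing the guardians. Only n^{1+o(1)} tickets can be valid, however much the adversary floods. A party that gets too few answers doubles its degree.

Sections 2 and 3 build the common coins that tickets need. Section 4 proves Theorem 1. Section 5, which can be read independently, proves Theorem 2.

## 2. Servers, boxes and polls

Throughout, n is large and *negligible* means n^{−ω(1)}. Let k be the least integer with 2^{k²} ≥ n·2^{22k} and k > 0. Put

K = 2^k, H = k², N = K^k = 2^H, θ = K^{−20}, λ = ⌈log² n⌉, 𝔽 = GF(2^{K²}).

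Then K = 2^{O(√log n)} and K^{22} ≤ N/n ≤ K^{24}. Missing or malformed values are read as 0 unless stated otherwise.

### Servers

Following Bracha's committee method [Br], we add N virtual machines called *servers*. Messages to and from servers follow a fixed schedule. Every server step below has a circuit of size K^{O(1)} and depth polylog n. The only nontrivial step is Reed–Solomon decoding, which reduces to linear algebra and is therefore in NC [Mu].

We use the following theorem of Ben-Or, Goldwasser and Wigderson [BGW]. See [CDN] for adaptive composable security and [HZ] for the broadcast it uses.

> Any γ parties with private channels can evaluate a randomized circuit of size σ and depth δ, with private outputs, using σ·poly(γ) bits and δ·poly(γ) rounds. The protocol is perfectly and universally composably secure, without erasures, against fewer than γ/3 adaptive corruptions.

**Lemma 3.** The parties can emulate the servers so that the adversary adaptively corrupts fewer than n servers. One emulated round costs polylog n rounds and K^{O(1)} bits per party.

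*Proof.* Give each server a committee of γ = O_ε(log n) seats, filled by independent random parties. A committee *fails* if at least γ/3 of its seats are corrupt. The probability that some allowed corrupt set makes n committees fail is at most 2^n N^n exp(−2ε²γn) = o(1). Fix committees for which this does not happen and each party has at most 2γN/n seats.

Treat a party as a committee all of whose seats it holds, and a server's state as a message to itself. Encode each bit sent to or from a server as the constant term of a random bivariate polynomial P of degree ⌈γ/3⌉−1 in each variable. Seat x of the sender gives P(x,y) to seat y of the receiver. In each round a committee securely evaluates the circuit that decodes its incoming messages, applies the server's step, and outputs fresh encodings.

If neither end has failed, the adversary sees and changes fewer than γ/3 rows and fewer than γ/3 columns. These reveal nothing about the bit, and decoding corrects them. Otherwise the adversary of the server model may learn the bit. If the sender has failed, it may also set the bit to whatever is decoded.

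When a committee fails, the simulator corrupts its server and learns the server's history. It then samples the unseen state of the committee from its conditional distribution, which it can do because it is unbounded. The simulation was perfect until that moment, so it remains perfect. ∎

### Boxes

Identify the servers with [K]^k. Halve this grid repeatedly, along coordinates taken in a fixed order. This gives a binary tree of *boxes* of height H whose side lengths are powers of two.

The following notions refer to an arbitrary moment, and "corrupt" means corrupted by that moment. A box Q of height h is *sound* if its corrupt fraction is at most θ_h = θ(1−h/(2H)). For sound Q, let G(Q) be the set of its servers that lie in no unsound subbox.

The maximal unsound subboxes of Q are disjoint, and each has corrupt fraction above θ_{h−1}. So they cover at most a fraction θ_h/θ_{h−1} of Q, and

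|G(Q)| ≥ |Q|/(2H). (1)

In particular, a sound box that is not a leaf has a sound child. The root has corrupt fraction below θ/K². Hence it is always sound, and the same argument gives |G(root)| ≥ (1−2K^{−2})N.

### Polls

Let A be Q or a child of Q. Give each server of Q a fixed list of Δ = θ^{−4} members of A with two properties:

- Each member of A occurs at most 3Δ times in total.
- For every X ⊆ A, all but θ|Q| of the lists estimate the density of X to within θ.

Random lists work. The first property follows from Chernoff's bound. The second fails with probability at most 4^{|Q|}(2e^{−2θ²Δ})^{θ|Q|} = o(1).

To *poll* A, each server of Q receives the values held by the members of its list.

## 3. Coins and almost-everywhere agreement

A coin will be the inner product of two long random vectors. Both vectors are stored in a tensor code, in the spirit of Spielman [Sp], so the adversary cannot change them once they are stored. It sees too few bits to predict their inner product.

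### 3.1 Tensor codes

Consider a box Q with sides m_1,…,m_k. An *array* for Q is a map from [8m_1]×…×[8m_k] to 𝔽, so it has K³|Q| positions. Identify [8K] with distinct elements of 𝔽.

A line in direction i is *valid* if it is the evaluation of a polynomial of degree less than m_i. A *codeword* is an array all of whose lines are valid. A codeword is determined by its *data*, its restriction to [m_1]×…×[m_k], which we view as a vector in 𝔽^Q. In dimension d this code has relative distance at least 2^{−d}.

**Lemma 4.** For a d-dimensional array g, let β be the sum, over all directions, of the fraction of invalid lines. If β < 8^{−d}/K, then g is within relative distance 4^d β of a codeword.

*Proof.* For d = 1 we must have β = 0. For d > 1, put m = m_d and cut g into 8m slices along the last coordinate. Call a slice good if its own parameter is at most 2β. At least half of the slices are good. By induction, each good slice z is within e = 2·4^{d−1}β of a codeword f_z.

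Choose m good slices, and let f be the codeword that interpolates their f_z. On a valid line in direction d that agrees with those m codewords, g equals f. This covers all but a fraction β+me of the lines in direction d.

So on every good slice z, the distance between f and f_z is at most β+(m+1)e ≤ K4^dβ < 2^{−d}. Hence they are equal.

A valid line of g in direction d that differs from f agrees with it in fewer than m places. It therefore differs from f in at least 3/4 of the good slices. Thus g and f differ on at most a fraction β+4e/3 ≤ 4^dβ of these lines. ∎

An array for Q is processed by an *acting box*, either Q or its parent, whose servers hold equally many positions. The array is *e-close* to f if all but a fraction e of its positions have an uncorrupted holder and agree with f.

In a *pass* in direction i, the lines in that direction are divided evenly among the acting servers in a fixed way, and the holders send each line to its server. An even division exists because the number of lines is a power of two and is at least 2|Q|.

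To *correct* an array, make passes in directions 1,…,k. In each pass a server decodes its lines, correcting up to a fraction 1/4 of errors, and becomes their holder.

**Lemma 5.** Suppose the acting box is sound and the array is e-close to a codeword f, where e < K^{−3}. Then the corrected array is K³θ-close to f.

*Proof.* We cover the errors after pass i by sets X_i and Y_i. Let X_0 be the set of initial errors and Y_0 = ∅. Let X_i be the union of the direction-i lines on which X_{i−1} has density above 1/8. Define Y_i in the same way from Y_{i−1}, and add the lines of corrupt servers. All other lines are decoded correctly.

The set X_i is a union of full subgrids in directions 1,…,i, and has density at most 8^i e. Since 8^k e < 1, the set X_k is empty. The density of Y_k is at most 8^kθ = K³θ. ∎

### 3.2 Three procedures

The procedures are defined together, by recursion on the height.

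**Store.** Each server u has an input a_u ∈ 𝔽. A leaf forms the constant array a_u. A larger box Q does the following with the array of each child separately.

1. The array is handed over to the servers of Q.
2. They make a pass in every direction, without changing the array or its holders. A server *complains* if it sees an invalid line.
3. They poll Q for complaints. A server votes to accept if its estimate of the complaining fraction is at most K^{−7}. They run Agree on these votes. A holder whose output is "reject" replaces its entries by 0.
4. They correct the array.

Finally, Q merges the two arrays with a pass in the direction along which Q was split. Let m be the children's side in this direction. A server receives corresponding lines of the two arrays, concatenates their first m entries, and encodes the result as a valid line of length 16m.

**Coin** (for |Q| ≥ K). The servers of Q choose uniform vectors a, a′ ∈ 𝔽^Q, one coordinate of each per server, and store both.

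To *open* the coin, the holders multiply the two arrays pointwise and make passes in directions 1,…,k. In pass i, a server decodes each of its lines to a polynomial of degree less than 2m_i. It replaces every entry of the line by the sum of that polynomial over [m_i]. At the end, each server outputs the first entry it holds.

**Agree** (on a bit). If |Q| ≤ K, the servers exchange their bits and take the majority. Otherwise they repeat the following λ times for each child.

1. Poll Q to estimate the fraction of ones.
2. Open a fresh coin of the child, poll the child for its first bit, and take the majority.
3. According to this bit, use the threshold 0.4 or 0.6. Adopt 1 if the estimate exceeds the threshold, and 0 otherwise.

This combines Rabin's voting [Ra] with the "one half is good" recursion of [BGP]; see also [LP]. To agree on a field element, run Agree on each of its bits. Parallel calls in a box share their coins.

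Each box needs only polylog n coins in the whole protocol. All coins are stored at the start, in parallel, in one sweep up the tree. The coins of height h−1 are ready when the sweep reaches height h. Thus the procedures take polylog n rounds and K^{O(1)} bits per server.

### 3.3 Analysis

For a sound box Q, define the *stored vector* â ∈ 𝔽^Q as follows.

- On G(Q) it equals a.
- On a maximal unsound subbox, take that subbox's array as it stood after step 3 in its parent, reading the entries of corrupt holders as 0. There, â is the data of the nearest codeword, with ties broken in a fixed way.

If Q is sound when the opening of a coin begins, the coin's *value* is r = ⟨â,â′⟩, evaluated at that moment. Otherwise define r to be a fresh uniform element.

**Lemma 6.** For each coin there is a random variable V such that (V,r) is within statistical distance 2^{−K} of (V, uniform). The variable V determines the entire execution before the opening, except for this coin's vectors and array entries at uncorrupted servers. It also determines the values of all previously opened coins.

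*Proof.* Fix all randomness other than a and a′. Let τ record, in order of occurrence, all complaint bits for this coin and all of its entries that the adversary sees. Let V consist of the fixed randomness and τ. The rest of the execution depends on a and a′ only through τ, so V determines what is claimed.

Each item of τ is a function of the earlier items and of just one of a and a′. So the pairs (a,a′) that produce a given τ form a product set.

Only transcripts τ that leave Q sound contribute to the distance. For this coin, a server handles O(kHK³) ≤ K⁴ field elements and produces at most 4H complaint bits. Such a τ therefore has at most (θK⁶+4H)|Q| ≤ 5H|Q| bits.

Fix such a τ. It determines G = G(Q). Given τ, the vector â outside G depends only on a outside G, because sibling arrays are processed separately until they are merged. The same holds for a′. After we also fix both vectors outside G, we have r = ⟨a_G,a′_G⟩ + constant.

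Lindsey's lemma (see [CG]) states that, for every product set E and every nontrivial additive character χ,

|𝔼[1_E · χ(⟨a_G,a′_G⟩)]| ≤ |𝔽|^{−|G|/2}.

By Fourier inversion, Pr[τ, r=z] differs from Pr[τ]/|𝔽| by at most this amount, for each z. Sum over τ and z, and use (1) and |Q| ≥ K. The distance is at most

2^{5H|Q| + 1 + K² − K²|Q|/(4H)} ≤ 2^{−K}. ∎

**Lemma 7.** Except with negligible probability, the following hold at every moment, for every sound box Q and every call completed in Q.

(a) After Agree, all but 4θ|Q| servers are uncorrupted and hold a common bit. If 0.65|Q| uncorrupted servers started with the same bit, it is the common bit.

(b) After Store, the array is K⁵θ-close to the codeword with data â.

(c) After an opening, all but K^{−9}|Q| servers are uncorrupted and output the coin's value.

*Proof.* In an iteration of Agree, let p be the fraction of Q that is uncorrupted and holds 1 when the opening begins. Call the iteration *lucky* if the threshold selected by the coin's value is at distance at least 0.1 from p. At least one of the two thresholds has this property, and V determines p.

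By Lemma 6, all λ iterations for a given child are unlucky with probability at most 2^{−λ}+2^{1−K}. By a union bound, we may assume that this never happens. The rest is a deterministic induction on the height. Leaves are immediate.

(a) A sound box with |Q| ≤ K has no corrupt server, so assume |Q| > K.

Suppose 0.65|Q| uncorrupted servers hold the same bit. Then after the next iteration all but 2θ|Q| servers are uncorrupted and hold that bit, whichever thresholds they use. This proves the second claim and shows that agreement persists.

Now take a lucky iteration for a sound child. Apply the poll property to the set of uncorrupted holders of 1, and to its union with the corrupt servers. All but 2θ|Q| lists give an estimate within 2θ of p. By (c) for the child, all but θ|Q| lists give the right threshold. At most θ|Q| servers are corrupt. All remaining servers adopt the same bit.

(b) First consider a sound child. After the handover its array is 2K⁵θ-close to the right codeword, so at most K⁸θ|Q| positions are in error. Each position lies on k lines. Hence at most K^{−11}|Q| uncorrupted servers complain, and by (a) the common decision is to accept. After step 3 the array is (2K⁵θ+4θ)-close to the right codeword.

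Next consider an unsound child. If the common decision is to reject, its array after step 3 is 4θ-close to zero. If the decision is to accept, then by (a) and the poll property at most 2K^{−7}|Q| uncorrupted servers complained. Read the entries of corrupt holders as 0. The parameter of Lemma 4 is then at most

k(2K^{−7} + θ + 8Kθ) ≤ K^{−6}.

So after step 3 the array is (K^{−4}+5θ)-close to a codeword. Since the code has distance at least 1/K, this codeword is the nearest one.

In every case Lemma 5 applies, and the corrected array is K³θ-close to the codeword used in the definition of â. By linearity, merging two codewords gives the codeword of their concatenated data. The children's lines have length at most 4K, so the merged array has error at most 8K·K³θ+θ ≤ K⁵θ.

(c) By (b) at the start of the opening, the product array is 3K⁵θ-close to the product of the two codewords. This bound allows for later corruptions.

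Without errors, every intermediate array has degree less than 2m_i in direction i, and the final array is the constant ⟨â,â′⟩. A pass turns an error fraction e into at most 4e+θ. So the final error fraction is at most K⁸θ. There are K³|Q| positions, so at most K^{11}θ|Q| = K^{−9}|Q| servers are affected. ∎

## 4. Blind tickets and degree escalation

Divide the servers as evenly as possible among the parties. The party to which a server is assigned is its *owner*.

To *announce* a value, every server sends its copy to its owner, who takes the majority. If a fraction e of the servers are wrong or corrupt, at most 3en parties misread the value. Announcing a root coin means opening a fresh coin of the root box and announcing the result.

At the start, each party gives its input to its servers. The root runs Agree and announces the output, which each party keeps as its *tentative bit*. Let v be the common bit. By Lemma 7(a), v equals the honest input if that is unanimous, and all but o(n) uncorrupted parties have tentative bit v.

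It remains to make every honest party decide v. Round s down to a power of two. We run phases D = 1,2,4,…,s, followed by one last phase.

### 4.1 The graph hierarchy

**Lemma 8.** For each D there are lists L(u) ∈ [n]^D, one for each server u, with these properties.

(i) Each party occurs at most 1.01ND/n times in all the lists together.

(ii) For every set U of at least N/20 servers, fewer than 400n/D parties occur fewer than ND/(40n) times in the lists of U.

*Proof.* Choose all entries at random. Chernoff's bound gives (i).

For (ii), fix U and a set of J = ⌈400n/D⌉ parties. Their expected number of occurrences in the lists of U is at least NDJ/(20n). They have at most half that many with probability at most exp(−NDJ/(160n)) ≤ e^{−2.5N}. There are at most 4^N choices of the two sets. ∎

### 4.2 Phase D

A *request* is a pair (j,q) with j ∈ [n] and q ∈ [λ]. A *ticket* for this request is a tuple (j,q,u,i) with L(u)_i = j. Fix an injection (j,p) ↦ [j,p] from pairs of parties into 𝔽.

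Only undecided parties make requests. All parties serve as guardians and owners.

1. Each undecided party j chooses independent uniform *guardians* g_{j,1},…,g_{j,λ} ∈ [n]. For every ticket (j,q,u,i), it chooses a uniform pad y ∈ 𝔽 and sends the ticket and y to g_{j,q}.

2. A root coin c is announced.

3. For each server u, its owner secretly chooses (i,q) uniformly from [D]×[λ]. We say that u *chooses* the request (j,q), where j = L(u)_i. The owner sends this ticket and its reading of c to j.

   Party j answers each ticket at most once, and only to the proper owner. Its answer is y + c·[j,g_{j,q}], using the value of c it was sent.

   The owner gives the answer to u as u's initial *hash*. If there is no answer, it gives u a uniform element.

4. For h = 1,…,H:
   - Every box of height h polls each child for its hash, taking majorities. It then runs Agree to obtain a pair (left, right).
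   - Server u gives its owner the entry w_h for the child that does not contain u. The owner sends w_h to j, who forwards it to g_{j,q}. Party j forwards at most one value per ticket and height.
   - Only now is a root coin r_h announced. Each server sets its hash to left + r_h·right.

5. The root's hash is announced. For each ticket received from its requester j, a party p computes the *chain*

   x_0 = y + c·[j,p],

   x_h = x_{h−1} + r_h w_h if u lies in the left child at height h,

   x_h = w_h + r_h x_{h−1} otherwise.

   It *accepts* j if some such chain ends in the root's hash. Put A = KN/n. If p accepts at most 2A parties, it sends its tentative bit to each of them.

6. Party j decides a bit if it received that bit from g_{j,q} for more than λ/2 indices q.

Step 4 is a Merkle tree [Me] in which each hash function is drawn after the openings have been sent, as in the sum-check protocol [LFKN].

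Let Z be the root hash computed from the root's common pair and the true value of r_H. Call an uncorrupted party *confused* if its tentative bit is not v, or if it misreads c, some r_h, or Z. By Lemma 7, only o(n) parties are confused.

Call a server u *good* if u ∈ G(root) and the following hold at every height h:

- u outputs the common pair of its box;
- at most a tenth of that box is corrupt or has the wrong r_h.

**Lemma 9.** Except with negligible probability:

(a) All but o(N) servers are good. For a good server, the chain that starts at its initial hash and uses its values w_h ends in Z.

(b) The uncorrupted, unconfused parties make at most N acceptances in total.

*Proof.* (a) By Lemma 7 and Markov's inequality, the fraction of servers that are not good is at most 2K^{−2} + H(8K²θ+10K^{−9}) = o(1).

For a good server u, we show by induction that at least 0.8 of its height-h box is uncorrupted and holds x_h. This is true for h = 0. Given it for h−1, the poll delivers x_{h−1} to all but a fraction 2θ of the parent. By Lemma 7(a), x_{h−1} is then the corresponding entry of the common pair. The other entry is w_h. At least a fraction 0.9−8K²θ of the box holds this pair and the true r_h, and so computes x_h. At the root this gives x_H = Z.

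(b) Consider two chains for the same server u with different pairs (j,p), computed with the true coin values. Their pads were delivered before c was opened, and their values x_0 coincide for at most one c.

Likewise, their values w_h were delivered before r_h was opened. If the chains differ at height h−1, they coincide at height h for at most one r_h.

There are polynomially many pairs of chains. By Lemma 6, with all but negligible probability no such pair ever coincides. So for each u, at most one pair (j,p) has a chain ending in Z. ∎

**Lemma 10.** Except with negligible probability, no uncorrupted party decides 1−v in phase D, and fewer than 400n/D uncorrupted parties remain undecided after it.

*Proof.* For the analysis, let every party draw guardians and every server make its choice at the start of the phase, whether or not these are used. Call these independent uniform variables the *secrets*.

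By Chernoff's bound and Lemma 8(i), the following hold except with negligible probability. Each party is the guardian of at most 2λ requests. Each request is chosen by at most 1.02N/(nλ) servers.

*Spoiling.* A party becomes *spoiled* when it is corrupted. Just before the replies in step 5, we also spoil every party that is confused or accepts more than A corrupt parties. By Lemma 9(b), the number of spoiled parties is at most

(1/3−ε)n + o(n) + n/K ≤ n/3.

An unspoiled party accepts at most A+2λ ≤ 2A parties. We may therefore analyze the execution in which unspoiled parties ignore the cap in step 5. It differs from the real one with negligible probability.

A server is spoiled when its owner is, or at the end of the phase if it is not good. A request (j,q) becomes *exposed* when j is corrupted or g_{j,q} is spoiled.

*An observer.* Consider an observer who knows the earlier phases, the randomness of the adversary and of all servers, and every initial hash. As the phase runs, it is also told:

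- which requests are exposed, together with their guardians, their pads, and the choices of the servers that chose them;
- the choice of every spoiled server.

Each pad of an uncorrupted party masks at most one answer. So we may sample that answer uniformly and define the pad from it when the request is exposed. In particular, if an unspoiled server chose an unexposed request, its initial hash is a fresh uniform element, independent of the secrets. This holds whether or not the requester answers.

The observer can now compute the views of all servers, and hence what every party reads in each announcement. It can also compute the view of a corrupted party in each of its three roles. The party's own requests and the requests it guards are exposed, and the choices of its servers are known. An unspoiled guardian's reply to it depends only on its tickets and on that guardian's readings. So the observer knows the adversary's view and can determine what is spoiled.

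The observer learns about the secrets only by asking whether one secret lies in a given set, or by learning one secret outright. Such questions preserve independence. Hence, given its view, the unknown secrets are independent and distributed as follows:

- An unexposed request has a uniform guardian among the unspoiled parties.
- An unknown choice is uniform among the pairs (i,q) that name unexposed requests.

*Safety.* Spoil the parties one at a time. When the i-th party is spoiled, each unknown guardian equals it with probability 1/(n−i+1), whichever party it is. So for an uncorrupted j, the number of its guardians among the first n/3 spoiled parties is dominated by Bin(λ,1/3).

Except with negligible probability, every uncorrupted party therefore has at most 0.4λ exposed requests. Unspoiled guardians send only v, so no uncorrupted party decides 1−v.

*Progress.* At most λ(n/3 + 0.4·2n/3) = 0.6λn requests are exposed, so at most 0.612N servers chose one. At most N/3+o(N) servers are spoiled. Hence the set U of servers whose choices are still unknown at the end has size at least N/20.

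Condition on the observer's final view, which determines U. By Lemma 8(ii), all but fewer than 400n/D parties occur at least ND/(40n) times in the lists of U. Let j be such a party, uncorrupted and undecided at the start of the phase. An unexposed request of j is chosen by no server in U with probability at most exp(−N/(40nλ)), which is negligible.

If some u ∈ U chooses it, then u is good, and neither u's owner nor the guardian is spoiled. By Lemma 9(a), the guardian accepts j and sends v. If j is still uncorrupted, this happens for at least 0.6λ of its requests, so j decides. ∎

### 4.3 The last phase

Fewer than 400n/s uncorrupted parties remain undecided. They use a variant of the random labels of [KS].

1. Each undecided j chooses s groups of λ independent uniform guardians. It sends each guardian the label in [s] of its group. A guardian keeps at most 2λ labels per sender.
2. A root coin is announced. Its bits specify a λ-wise independent function φ: [n] → [s].
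3. A party sends its tentative bit to every j from which it kept the label φ(j), provided there are at most Kn/s such j.
4. Party j decides a bit if more than half of one of its groups sent that bit.

Since s ≤ n, Chernoff's bound shows that, with all but negligible probability, no label of an uncorrupted party is discarded.

The labels are fixed before the coin is opened, and each sender matches with probability at most 2λ/s. Counting λ-subsets of matching senders and applying Lemma 6, a given guardian has more than Kn/s matches with probability at most (4λ/K)^λ+2^{−K}. So parties that read the coin correctly may be assumed to ignore the cap.

Spoil the parties that are corrupted, misread the coin, or have the wrong tentative bit. There are at most n/3 of them. The safety argument of Lemma 10 applies, with the guardians as the only secrets. It shows that every group of an uncorrupted party has at most 0.4λ spoiled members. Thus no group has a majority for 1−v, and group φ(j) has a majority for v.

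### 4.4 Proof of Theorem 1

We have shown that every honest party decides v. There are O(log n) phases, each of polylog n rounds.

In phase D, an undecided party has at most 1.01λND/n tickets, so it sends D·K^{O(1)} bits for them. By Lemma 10, at most 800n/D uncorrupted parties enter the phase undecided. Emulating servers and serving as owner and guardian cost every party K^{O(1)} bits.

In the last phase, each undecided party sends s·K^{O(1)} bits of labels, and each party sends at most Kn/s replies.

Since √n/2 ≤ s ≤ n, we obtain S ≤ s·K^{O(1)} and B ≤ (n²/s)·K^{O(1)}. ∎

## 5. The lower bound

We show an honest party j many simulated executions alongside the real one, extending the attacks of [HKK, BCG]. Party j sends too few bits to react to most of them. The new step is to show that the real execution cannot react to j either, because j's messages are hidden in a flood of junk.

The notation of this section is independent of the previous ones. Let h²(P,Q) = 1−Σ√(PQ) be the squared Hellinger distance. We use three standard facts [BJKS]:

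- h is a metric, and TV ≤ √2·h.
- h² is jointly convex and does not increase under processing.
- If a fair bit ξ selects whether W has law P or Q, then I(ξ;W) ≥ h²(P,Q).

Put Λ = log(nR) and m = ⌊t/3⌋. Suppose, for a contradiction, that SBΛ ≤ c·m² for a sufficiently small constant c > 0.

We may assume S ≤ B. We may also assume that no party ever sends more than S bits, since cutting it off changes only executions that already fail.

A *history* is a sequence of R messages on one link, of total length at most S. Let ⊥ be the empty history.

### 5.1 Flooded worlds

Fix a set F of m parties, and let O be the rest. Let κ_{ji}, for j ∈ F and i ∈ O, be distributions on histories, to be chosen later.

In *world v*, the parties of O run the protocol with input v. Each j ∈ F independently has type T_j = *silent* with probability 1/4, and *noisy* otherwise. A silent party sends nothing. A noisy party j sends to each i ∈ O, independently, a history drawn from κ_{ji} with probability 1/3, and ⊥ otherwise. Call the vector of histories sent by j its *row*.

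List the messages sent by O in blocks, ordered by round and then by sender. Stop after the first block that takes the total above B bits, if there is one. Call this list Π. Its messages have at most 2B bits in total.

Let P^v_{j,y} be the law of (T_{−j},Π) when row j is replaced by a fixed vector y. We also write ⊥ for the empty row, and x·e_i for the row with x in position i and ⊥ elsewhere. Define

a^v_{ji} = 𝔼_{x∼κ_{ji}} h²(P^v_{j,⊥}, P^v_{j,x·e_i}).

The next lemma adapts the set-disjointness argument of [BJKS].

**Lemma 11.** For every κ and v, Σ_{j,i} a^v_{ji} = O(BΛ).

*Proof.* Fix i. Let π_i consist of the messages of Π to or from i, together with the stopping point. Let X_j be entry i of row j. Let U_j consist of T_j and the rest of row j. Since the parties have private coins,

Pr[Π | X,U] = α(π_i,X)·β(Π,U) (2)

for some functions α and β.

Generate row j as follows. Draw x_j from κ_{ji}, draw a noisy value u_j for U_j, and draw a fair mode in {1,2}. Call these three variables D_j. Then draw a fair bit ξ_j, and set

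- (X_j,U_j) = (⊥,u_j) if ξ_j = 0;
- (X_j,U_j) = (x_j,u_j) if ξ_j = 1 and the mode is 1;
- (X_j,U_j) = (⊥,∅) if ξ_j = 1 and the mode is 2, where ∅ means silent.

This gives the correct distribution. The bits ξ_j are independent given D, so

Σ_j I(ξ_j;π_i | D) ≤ Ent(π_i), (3)

where Ent is Shannon entropy.

Fix j, D_{−j}, x = x_j and u = u_j. Write Q_{X,U} for the law of π_i when row j is set to (X,U). Given D_{−j}, the variables X_{−j} and U_{−j} are independent. So (2) gives Q_{x,∅}Q_{⊥,u} = Q_{x,u}Q_{⊥,∅} pointwise, and hence

h(Q_{⊥,u},Q_{x,∅}) = h(Q_{x,u},Q_{⊥,∅}).

Put h_1 = h(Q_{⊥,u},Q_{x,u}) and h_2 = h(Q_{⊥,u},Q_{⊥,∅}). Two uses of the triangle inequality give

h²(Q_{⊥,∅},Q_{x,∅}) ≤ (h_1+2h_2)² ≤ 5(h_1²+h_2²).

The expectation of the right side is at most 10·I(ξ_j;π_i | D).

By (2), given D_{−j}, π_i and U_j = ∅, the law of (T_{−j},Π) does not depend on X_j. Processing and convexity therefore give a^v_{ji} ≤ 10·I(ξ_j;π_i | D). By (3), Σ_j a^v_{ji} ≤ 10·Ent(π_i).

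Finally, each message occurs in at most two of the π_i. A nonempty message of length ℓ can be encoded with its endpoints and round in O(ℓ+Λ) bits. Thus Σ_i Ent(π_i) = O((B+n)Λ) = O(BΛ). ∎

The next argument is due to Jayram [Ja].

**Lemma 12.** h²(P^v_{j,⊥},P^v_{j,y}) ≤ 4 Σ_i h²(P^v_{j,⊥},P^v_{j,y_i·e_i}).

*Proof.* For A ⊆ O, let P_A be the law obtained when row j is y on A and ⊥ elsewhere. Given T_{−j}, the junk sent to different parties is independent. So the probability of any outcome is a product in which each factor depends on at most one entry of row j.

For disjoint A and A′ this gives P_A P_{A′} = P_∅ P_{A∪A′}, and so h(P_A,P_{A′}) = h(P_∅,P_{A∪A′}).

Euclidean vectors z_0,…,z_q satisfy Σ_{1≤a<b≤q}‖z_a−z_b‖² ≤ q·Σ_a‖z_a−z_0‖². Apply this to the square roots of the laws. Averaging over perfect matchings shows that q disjoint sets, with q even, can be merged in pairs so that the sum of their h²(P_∅,P_A) grows by a factor of at most q/(q−1).

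Start from the singletons, padded with empty sets to a power of two, and merge until one set remains. The total factor is at most ∏_{ℓ≥1}(1−2^{−ℓ})^{−1} < 4. ∎

### 5.2 Choosing the junk

Let L = Θ(SΛ) be an even integer, with a sufficiently large implied constant. For each j ∈ F, define the following *ideal experiment*.

Draw independent inboxes I_1,…,I_L. The inbox I_ℓ consists of the messages of Π addressed to j under P^v_{j,⊥}, where v = ℓ mod 2. *Merge* the inboxes by taking, for each sender and round, the first nonempty message. Run j with input 0 on the merged inbox.

Let Y consist of j's output and its histories Y_i to the parties i ∈ O. Let ν_j be the law of Y.

Put p = S/m. For x ≠ ⊥ define

κ′_{ji}(x) = Pr[Y_i=x] / max(p, Pr[Y_i≠⊥]),

and put the remaining mass on ⊥. The map κ ↦ κ′ is a continuous map from a finite product of simplices to itself. By Brouwer's theorem it has a fixed point, which we use as κ.

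Call i *heavy* for j if Pr[Y_i≠⊥] > p. At most m parties are heavy. For every other i and every x ≠ ⊥, we have Pr[Y_i=x] = p·κ_{ji}(x).

Let ȳ be the row of y with its heavy entries replaced by ⊥. By Lemma 12,

𝔼_{y∼ν_j} h²(P^v_{j,⊥},P^v_{j,ȳ}) ≤ 4p·Σ_i a^v_{ji}. (4)

Let σ_j be the expected number of senders to j under P^v_{j,⊥}, summed over both v. This law is that of world v conditioned on an event of probability 1/4, so Σ_j σ_j ≤ 16B. By Lemma 11 and Markov's inequality, we can fix j with

σ_j ≤ 48B/m and Σ_{v,i} a^v_{ji} = O(BΛ/m).

Write ν = ν_j. For small c, (4) now gives, for both v,

𝔼_{y∼ν} TV(P^v_{j,⊥},P^v_{j,ȳ}) ≤ 0.1. (5)

The inboxes are independent, so Σ_ℓ I(I_ℓ;Y) ≤ Ent(Y) = O(SΛ). By Pinsker's inequality and the choice of L, for each v there is an index ℓ ≡ v (mod 2) with

TV(law(I_ℓ,Y), law(I_ℓ)×ν) ≤ 0.1. (6)

### 5.3 The attack

Fix v and this index ℓ. In the *real experiment*, the parties of O run with input v, and F∖{j} floods as in world v. Party j runs as in the ideal experiment, except that I_ℓ is replaced by the messages that O actually sends it. Its messages to parties of O that are not heavy are delivered.

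This experiment can be viewed as an attack in two ways.

*First, let F be corrupt and O honest.* With probability at least 0.99, all of O outputs v and sends at most B bits in total.

*Second, let j be honest.* The adversary samples the other L−1 inboxes in advance. It corrupts F∖{j}, the heavy parties, and all senders in those inboxes. It gives up if there are more than m such senders. This has probability at most 48BL/m² ≤ 0.1 for small c. Otherwise it corrupts fewer than 3m ≤ t parties, and some party of O stays honest.

The corrupt members of O run the protocol, except that they carry out the merge in their messages to j, and the heavy ones ignore j. This static attack reproduces the real experiment.

Combining the two views, with probability at least 0.88, party j outputs v and Π is not stopped. Now modify the experiment so that j gets no messages from the real world beyond the stopping point of Π. It still outputs v with probability at least 0.88.

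Let P_y(I) be the probability of the inbox I under P^v_{j,y}. Let Q(y|I) be the probability that Y = y in the ideal experiment when I_ℓ is fixed to I.

Fix the randomness of both sides. By induction on rounds, their interaction produces (I,y) exactly when the world produces I on the fixed row ȳ and j produces y on the fixed inbox I. So in the modified experiment, (I,Y) has law

ρ(I,y) = P_ȳ(I)·Q(y|I).

Compare this with μ(I,y) = P_⊥(I)·ν(y). On the support of μ, put f = P_ȳ(I)/P_⊥(I) and g = Q(y|I)/ν(y). By (5) and (6),

TV(μ,ρ) = 𝔼_μ(1−fg)_+ ≤ 𝔼_μ(1−f)_+ + 𝔼_μ(1−g)_+ ≤ 0.2.

Hence under ν the output is v with probability at least 0.68. But ν does not depend on v, so this cannot hold for both v = 0 and v = 1. This contradiction proves Theorem 2. ∎
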